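\documentclass[a4paper,10pt]{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\vo}{\mathrm{dvol}}
\newcommand{\ov}{\overline}
\newcommand{\ti}{\widetilde}
\newcommand{\s}{\mathrm{scal}}
\newcommand{\Div}{\mathrm{div}}
\newcommand{\ind}{\mathrm{ind}\,}
\newcommand{\at}{\alpha^{\mathrm{top}}}
\newcommand{\EG}{\underline{E}\Gamma}
\newcommand{\G}{\mathcal{G}}
\renewcommand{\d}{\mathrm{d}}

\newtheorem{lem}{Lemma}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{defi}[lem]{Definition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}

\theoremstyle{definition}
\newtheorem{ex}[lem]{Example}
\newtheorem{rem}[lem]{Remark}

\title{Positive Yamabe invariant and the $KO$-fundamental class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the fundamental class of a closed spin manifold with positive Yamabe invariant vanishes in the equivariant $KO$-homology of the classifying space for proper actions. Nothing is assumed about the fundamental group. This proves the stable Gromov--Lawson conjecture for all torsion-free groups, and the conjecture itself in dimension $n\geq 5$ for all groups of cohomological dimension at most $n+4$. The proof uses families of metrics of bounded geometry on the universal cover.
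\end{abstract}

\section{Introduction}

By the solution of the Yamabe problem, every conformal class on a closed manifold $M$ of dimension $n\geq 3$ contains a metric of constant scalar curvature. Its sign is that of the Yamabe constant $Q(M,g)$. The supremum $\sigma(M)$ of these constants over all metrics is the \emph{Yamabe invariant} of $M$. It is positive exactly when $M$ has a metric of positive scalar curvature, and the most basic question about it is the following.\\

{\it Which closed manifolds have positive Yamabe invariant?}\\

For simply connected manifolds of dimension $n\geq 5$ the answer is due to Gromov and Lawson \cite{GL80} and Stolz \cite{St92}. The only obstruction is the $KO$-valued index $\alpha(M)$ in the spin case.

Now let $M$ be a closed connected spin manifold with fundamental group $\Gamma$ and universal cover $\ti M$. The Dirac operator defines a fundamental class $[\ti M]\in KO_n^\Gamma(\ti M)=KO_n(M)$. We denote by
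\[ \at(M)\in KO_n^\Gamma(\EG) \]
its image in the classifying space for proper actions \cite{BCH}. If $\Gamma$ is torsion-free, this is the image of the fundamental class in $KO_n(B\Gamma)$. The conjecture of Gromov and Lawson \cite{GL83} predicts that the latter class decides the question.

Rosenberg \cite{Ro} proved that $\sigma(M)>0$ forces $\at(M)$ to lie in the kernel of the assembly map
\[ \mu: KO_n^\Gamma(\EG)\to KO_n(C^*_r(\Gamma;\R)). \]
The injectivity of $\mu$ is a strong form of the Novikov conjecture. It has been established only under additional hypotheses on $\Gamma$, and results on the Gromov--Lawson conjecture have depended on it, cf.\ \cite{RS01,St02}.

Recently, obstructions were found that hold for every group. Ma, Wang, Xie, Yu and Zhu \cite{MWXYZ} showed that the simplicial volume vanishes. In \cite{OA} it is proved, even without a spin structure, that $M$ is rationally inessential. The closest work known to us is the preprint \cite{Ah} on the higher $\widehat A$-genera. All of these are rational invariants. They do not detect torsion classes, and their vanishing does not suffice for existence. We prove the integral statement.

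\begin{thm}\label{main}
Let $M^n$, $n\geq 3$, be a closed connected spin manifold with arbitrary fundamental group $\Gamma$. If $\sigma(M)>0$, then $\at(M)=0$ in $KO_n^\Gamma(\EG)$.
\end{thm}

Combined with known existence results, this gives necessary and sufficient conditions. Let $J$ be a Bott manifold, i.e.\ a closed simply connected spin $8$-manifold with $\widehat A(J)=1$.

\begin{cor}\label{GL}
Let $M^n$, $n\geq 3$, be a closed connected spin manifold whose fundamental group $\Gamma$ is torsion-free.\\
\textbf{i)} We have $\sigma(M\times J^k)>0$ for some $k\geq 0$ if and only if $\at(M)=0$.\\
\textbf{ii)} If $n\geq 5$ and $\Gamma$ has cohomological dimension at most $n+4$, then $\sigma(M)>0$ if and only if $\at(M)=0$.
\end{cor}

The last equivalence does not hold for all torsion-free groups \cite{DSS}, so some stabilization or restriction is needed.

The stable Gromov--Lawson--Rosenberg conjecture \cite{RS95} is statement i) with $\mu(\at(M))$ in place of $\at(M)$. It is known to follow from the injectivity of $\mu$. We obtain the converse.

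\begin{cor}\label{Nov}
For a finitely presented torsion-free group, the stable Gromov--Lawson--Rosenberg conjecture is equivalent to the injectivity of $\mu$ in all degrees.
\end{cor}

We work on $\ti M$. With the lifted metric, this is an almost homogeneous manifold of bounded geometry and uniformly positive scalar curvature, as studied in \cite{Gr}. We enlarge the metric until a given collection of functions has small differentials, while a weighted scalar curvature stays positive. The underlying identity goes back to the work of Schoen and Yau on Jang's equation \cite{SY}. Flattening functions by such graph deformations is the method of the recent work above, see in particular \cite{Ah}. We claim no novelty for this idea, and we prove in full the version that we need.

The deformations are carried out one after another, so they destroy the action of $\Gamma$. We restore it by letting their order depend on a parameter in a free $\Gamma$-space. For this we need a curvature loss that does not depend on the number of deformations. The resulting family of Dirac operators is invertible, and its index is the pullback of a Poincar\'e dual of the fundamental class. (Family indices were used to detect classes of groups in \cite{CGM}, among other places.) If $\Gamma$ has torsion, free parameter spaces only see a completion of equivariant $KO$-theory. We show that no information about the class of $\ti M$ is lost there.\\

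Section \ref{prel} collects the facts on weighted scalar curvature, and Section \ref{flat} contains the deformation. Theorem \ref{main} and its corollaries are proved in Section \ref{vanish}. The quasilinear equation that defines the deformation is solved in Appendix \ref{app}.

\section{Preliminaries}\label{prel}

In this section and the next, $(X^n,g_0)$ is a manifold of bounded geometry: it is complete, its injectivity radius is positive, and all covariant derivatives of the curvature are bounded. We write $C_b^\infty$ for the Fr\'echet space of functions or tensors that are bounded together with all covariant derivatives. Let $\G$ be the set of metrics $g\in C_b^\infty$ with $g\geq g_0$. All of them have bounded geometry.

The measure $m=\vo_{g_0}$ is kept fixed throughout, and $\Div_m$ is the divergence with respect to it.

\begin{defi}
For $g\in\G$ write $m=e^{-f}\vo_g$. The \emph{weighted scalar curvature} of $g$ is (cf.\ \cite{Per})
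\[ S(g)=\s_g+2\,\Div_g\nabla f-|\d f|_g^2 .\]
\end{defi}

In particular, $S(g_0)=\s_{g_0}$.

\begin{lem}\label{lich}
Let $X$ be spin and $g\in\G$. Let $D_E$ be the Dirac operator of $g$ twisted by a bundle with a metric connection of curvature $R^E$. Then all compactly supported sections $\xi$ satisfy
\[ \Vert D_E\xi\Vert_2^2\geq \int_X\Big(\tfrac14 S(g)-c_n|R^E|_g\Big)|\xi|^2\,\vo_g, \]
where $c_n$ depends only on $n$.
\end{lem}

\begin{proof}
For a compactly supported Lipschitz function $\phi$ we have
\[ \int_X 2\phi^2\,\Div_g\nabla f\,\vo_g=-4\int_X\phi\langle \d\phi,\d f\rangle\vo_g\leq \int_X\big(4|\d\phi|^2+\phi^2|\d f|^2\big)\vo_g. \]
Hence $\int (4|\d\phi|^2+\s_g\phi^2)\geq\int S(g)\phi^2$. We take $\phi=|\xi|$ and use Kato's inequality and the Schr\"odinger--Lichnerowicz formula.
\end{proof}

Next, we compute what happens when the metric is stretched along a gradient.

\begin{lem}\label{stretch}
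Let $u$ be a smooth function without critical points on an open subset of $(X,g)$, and put $p=|\d u|$ and $\nu=\nabla u/p$. Let $W=W(p)>1$ be smooth with $0\leq pW'\leq 2W$. Set
\[ \ov g=g+(W^2-1)\,\nu^\flat\otimes\nu^\flat,\qquad a=\sqrt{1-W^{-2}},\qquad h=\Div_m(a\nu). \]
Then $\ov g^{-1}=g^{-1}-a^2\nu\otimes\nu$ and
\[ S(\ov g)\geq S(g)+(\nu a)^2+h^2+2a\,\nu h. \]
\end{lem}

\begin{proof}
The formula for the inverse is immediate. Locally, $g=\phi^2\d u^2+g_u$ with $\phi=1/p$ and metrics $g_u$ on the level sets $\Sigma$. Let $A$ be their second fundamental form and $H_0=\mathrm{tr}A$. The Gauss and Riccati equations give
\[ \s_g=\s_\Sigma-|A|^2-H_0^2-2\nu H_0-2\phi^{-1}\Div_\Sigma\nabla^\Sigma\phi .\]
Moreover,
\[ \Div_g\nabla f=\Div_\Sigma\nabla^\Sigma f+\langle\nabla^\Sigma\log\phi,\nabla^\Sigma f\rangle+\nu\nu f+H_0\,\nu f .\]
Put $H=\Div_m\nu=H_0-\nu f$ and $f_1=f-\log\phi$. Adding up, we obtain
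\begin{equation}\label{fol}
S(g)=S_\Sigma-|\nabla^\Sigma\log\phi|^2-|A|^2-H^2-2\nu H,
\end{equation}
where $S_\Sigma=\s_\Sigma+2\,\Div_\Sigma\nabla^\Sigma f_1-|\nabla^\Sigma f_1|^2$.

Since $m=e^{-f_1}\d u\,\vo_{g_u}$, the term $S_\Sigma$ is the same for $g$ and $\ov g$. With $b=1/W$, the quantities $\phi$, $\nu$, $A$ are replaced by $W/p$, $b\nu$, $bA$. The assumption on $W$ says $|pW'/W-1|\leq 1$. Thus $|\nabla^\Sigma\log (W/p)|\leq|\nabla^\Sigma\log\phi|$.

For a function $c$ let $q(c)=(\Div_m(c\nu))^2+2c\,\nu(\Div_m(c\nu))$. From $\Div_m(c\nu)=cH+\nu c$ we get
\[ q(c)=c^2(H^2+2\nu H)+2H\,\nu(c^2)+\nu\nu(c^2)-(\nu c)^2 .\]
As $a^2+b^2=1$, this gives $q(1)-q(b)=q(a)+(\nu a)^2+(\nu b)^2$. Finally, \eqref{fol} for both metrics yields $S(\ov g)-S(g)\geq q(1)-q(b)$, which proves the claim.
\end{proof}

\section{Flattening of functions}\label{flat}

The aim of this section is to halve the Lipschitz constants of many functions, at a cost that is only logarithmic in their number.

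We fix $T\geq 16$ and $\delta>0$ and put $\theta=1/\log T<\frac12$ and $\epsilon=T^{-1/2}$. We choose a smooth function $\psi:[0,\infty)\to[\epsilon^2,1]$ with
\[ \psi=\epsilon^2 \text{ on } [0,\tfrac18],\qquad \psi=1\text{ on }[\tfrac14,\infty),\qquad 0\leq\psi'\leq 16. \]
For $t\in[0,16]$ we define functions of $p\geq 0$ by
\[ W=\sqrt{1+t\psi p^2},\qquad w=\frac{\sqrt\psi\, p}{W},\qquad \varphi=(\epsilon^2+w^2)^{\frac{1-\theta}{2}} .\]
Note that $w\leq p$. Since $t\psi'p^3\leq 4$, we also have $0\leq pW'\leq 2W$. On $(-\delta,\delta)$ let $\lambda(s)=\frac{\pi}{\theta\delta}\tan\frac{\pi s}{2\delta}$, so that
\begin{equation}\label{ric}
\lambda'=\lambda_0+\tfrac\theta2\lambda^2,\qquad \lambda_0=\frac{\pi^2}{2\theta\delta^2}.
\end{equation}
Given $g\in\G$ and $v\in C_b^\infty(X)$, we consider the equation
\begin{equation}\label{eq}
\Div_m\Big(\frac{\sqrt{\psi(p)}}{W(p)}\,\nabla u\Big)=\lambda(u-v)\,\varphi(p),\qquad p=|\d u|_g .
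\end{equation}
By Lemma \ref{exist} in the Appendix, it has a unique solution $u\in C_b^\infty(X)$ with $\sup|u-v|<\delta$. This solution depends continuously on $(g,v,t)$.

\begin{defi}\label{step}
The \emph{step} with data $v$ and weight $t$ replaces $g$ by $g+t\psi(p)\,\d u\otimes\d u\in\G$. The solution $u$ is called its \emph{output}. For $L>0$, the step \emph{at scale $L$} is the step for $v/L$ and $\delta/L$, with the output multiplied by $L$.
\end{defi}

A step of weight zero does not change the metric. By uniqueness, steps commute with the isometries of $(X,g_0)$.

\begin{prop}\label{half}
Let $g\in\G$, $v_1,\dots,v_l\in C_b^\infty(X)$ and $t_1,\dots,t_l\in[0,16]$ with $\sum t_i\leq T$. Assume that $|\d v_i|_g\leq L$ whenever $t_i>0$. Starting from $g$, perform the steps with data $v_i$ and weights $t_i$ at scale $L$ one after another. Let $u_i$ be the outputs and $\ov g$ the final metric. Then $|u_i-v_i|<\delta$, and
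\begin{itemize}
\item[a)] $S(\ov g)\geq S(g)-1100\,n\,L^2\delta^{-2}\log T$,
\item[b)] if $\sum_{i\in \mathcal I}t_i=16$, then $u=\frac1{16}\sum_{i\in \mathcal I}t_iu_i$ satisfies $|\d u|_{\ov g}\leq L/2$.
\end{itemize}
\end{prop}

It is essential that the bound in a) does not involve $l$.

\begin{proof}
We may assume that $L=1$ and that all $t_i$ are positive. Let $g_i$ be the metric after the $i$-th step. The quantities $p_i,\nu_i,w_i,\varphi_i$ of that step refer to the metric $g_i'$ just before it.

a) By continuity, it suffices to consider a point at which each $u_i$ is either regular or locally constant. Steps of the second kind do not change the metric near this point, and we leave them out.

Consider one of the other steps and drop its index. Let $F=\lambda(u-v)\varphi$. Lemma \ref{stretch} applies with $a=\sqrt t\,w$, and \eqref{eq} says that $h=\sqrt t\,F$. So $S$ increases by at least
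\[ t\big[(\nu w)^2+F^2+2w\,\nu F\big]. \]
We have $w\,\nu\varphi=c\,\varphi\,\nu w$ with $0\leq c\leq 1-\theta$. Therefore,
\begin{align*}
(\nu w)^2+F^2+2w\,\nu F&=(\nu w)^2+F^2+2cF\,\nu w+2w\varphi\lambda'\,(p-\nu v)\\
&\geq \theta\lambda^2\varphi^2+2w\varphi\lambda'\,(p-\nu v).
\end{align*}
This is nonnegative unless $p<\nu v$, and in that case we call the step \emph{bad}. As the metrics increase, a bad step satisfies
\begin{equation}\label{bad}
w\leq p<\nu v\leq|\nu|_g\leq 1 .
\end{equation}
In particular, $\varphi\geq w^{1-\theta}\geq w$. With \eqref{ric} we get
\[ \theta\lambda^2\varphi^2+2w\varphi\lambda'(p-\nu v)\geq\theta\lambda^2\varphi(\varphi-w)-2\lambda_0w\varphi\geq-2\lambda_0(\epsilon^2+w^2)^{1-\frac\theta2}. \]
We sum over the steps and apply H\"older's inequality:
\begin{equation}\label{sum}
S(g)-S(\ov g)\leq 2\lambda_0\,T^{\frac\theta2}\Big(\sum_{i\text{ bad}}t_i(\epsilon^2+w_i^2)\Big)^{1-\frac\theta2}.
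\end{equation}

It remains to bound the last sum. By Lemma \ref{stretch}, $(g_i')^{-1}-g_i^{-1}=t_iw_i^2\,\nu_i\otimes\nu_i$. These differences telescope, and taking the trace with respect to $g$ gives
\[ \sum_i t_iw_i^2|\nu_i|_g^2=\mathrm{tr}_g(g^{-1}-\ov g^{-1})\leq n. \]
If a bad step has $p_i\leq\frac18$, then $w_i^2\leq\epsilon^2$. Otherwise $|\nu_i|_g>\frac18$ by \eqref{bad}. As $T\epsilon^2=1$, the sum in \eqref{sum} is at most $2+64n$. With $T^{\theta/2}=\sqrt e$ and $2\lambda_0=\pi^2\delta^{-2}\log T$, claim a) follows.

b) Let $\xi$ be a unit vector for $\ov g$. The indices with $p_i\leq\frac14$ satisfy $|\d u_i(\xi)|\leq\frac14$, so they contribute at most $\frac14$ to $|\d u(\xi)|$. For the remaining indices $\psi(p_i)=1$, and hence the sum of $t_i\,\d u_i(\xi)^2$ over them is at most $\ov g(\xi,\xi)=1$. By the Cauchy--Schwarz inequality they contribute at most $\frac1{16}\sqrt{16}=\frac14$.
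\end{proof}

\section{Vanishing of the fundamental class}\label{vanish}

Let $M$ be as in Theorem \ref{main}. We choose a metric with scalar curvature at least $2$ and lift it to a metric $g_0$ on $X=\ti M$. The proof has three parts. First, we map $X$ to a proper $\Gamma$-manifold $N$. Then we show in Lemma \ref{detect} that the image of $[X]$ is detected by ordinary family indices. Finally, we show in Lemma \ref{zero} that these indices are zero.\\

Fix $o\in X$. For $R>\mathrm{diam}\,M$ let
\[ T=16\,\#\{\gamma\in\Gamma\ |\ \mathrm{dist}(\gamma o,o)\leq 4R\}. \]
Since $X$ has at most exponential volume growth, $\log T=O(R)$. For $k\geq0$ put
\[ L_k=2^{1-k}R^{-1},\qquad \delta_k=2^{-4-k/2}. \]
We fix $R$ so large that
\begin{equation}\label{choice}
1100\,n\log T\sum_{k\geq 0}L_k^2\delta_k^{-2}\leq 1,\qquad\text{and note that}\qquad\sum_{k\geq0}\delta_k<\tfrac14 .
\end{equation}

Let $P$ be the set of all $z\in[0,1]^\Gamma$ such that $\max_\gamma z_\gamma=1$ and $\{\gamma o\ |\ z_\gamma>0\}$ has diameter at most $4R$. This is a locally finite cube complex on which $\Gamma$ acts properly and cocompactly. The open sets $P_\gamma=\{z\in P\ |\ z_\gamma>0\}$ cover $P$.

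Choose a smooth function $v:X\to[0,1]$ with $v=1$ on $B_R(o)$, $v=0$ outside $B_{2R}(o)$ and $|\d v|\leq L_0$. Put $v_\gamma=v\circ\gamma^{-1}$. Let $\beta:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,\frac14]$ and equal to $1$ on $[\frac34,\infty)$. Any collection $v'=(v'_\gamma)$ of smooth functions with $|v'_\gamma-v_\gamma|\leq\frac14$ defines a map
\[ z[v']=(\beta\circ v'_\gamma)_{\gamma\in\Gamma}:X\to P. \]
The map $z[v]$ given by the collection $(v_\gamma)$ itself is equivariant.

\begin{lem}\label{target}
There are a Riemannian manifold $N$ without boundary on which $\Gamma$ acts isometrically, properly and cocompactly, an equivariant map $j:P\to N$, and a number $r>0$ below the injectivity radius of $N$, such that:\\
\textbf{i)} $N$ has an equivariant spin structure, and $\dim N$ is divisible by $8$.\\
\textbf{ii)} For some $K=SU(d)$ there is a $\Gamma$-equivariant principal $K$-bundle $\ti Y\to N$ on whose total space $\Gamma$ acts freely.\\
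\textbf{iii)} Locally, $j$ is the restriction of a smooth map of finitely many coordinates.\\
\textbf{iv)} For each $y\in N$, the set $j^{-1}(B_{2r}(y))$ lies in some $P_\gamma$.
\end{lem}

\begin{proof}
After subdivision, $P$ is a finite proper $\Gamma$-CW complex. By L\"uck and Oliver \cite[Sect.~2]{LO}, there is a Hermitian $\Gamma$-vector bundle over $P$ such that every isotropy group acts on the corresponding fibre by a nonzero multiple of its regular representation. After adding the inverse of its determinant line, it has structure group $K=SU(d)$ for some $d$. Let $F\to P$ be the associated principal $K$-bundle. Then $\Gamma$ acts freely on $F$.

The quotient $F/\Gamma$ is a finite $K$-CW complex. So it is an equivariant neighbourhood retract in an orthogonal representation $V$ of $K$ \cite{Ja}. By adding trivial summands we arrange that $\dim V-\dim K$ is divisible by $8$. Let $\rho\geq0$ be a smooth, proper, invariant function on $V$ with zero set $F/\Gamma$, and let $c>0$ be a small regular value. Then
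\[ Y=\{(x,s)\in V\oplus\R\ |\ \rho(x)+s^2=c\} \]
is a closed $K$-manifold that retracts equivariantly onto $F/\Gamma\times\{\sqrt c\}$. Let $\ti Y\to Y$ be the pullback of the covering $F\to F/\Gamma$. Since $\ti Y$ maps to $F$, the group $K$ acts freely on it.

Put $N=\ti Y/K$ and choose a $\Gamma$-invariant metric. This gives ii). The bundle $TN\oplus(\ti Y\times_K\mathfrak{su}(d))\oplus\R$ is associated with the representation $V\oplus\R$. As $K$ is simply connected, its orthogonal representations lift to the spin group, and i) follows.

By construction, there are equivariant maps $j_0:P\to N$ and $\pi:N\to P$ with $\pi\circ j_0=\mathrm{id}$. Choose $r$ small, so that each ball of radius $3r$ lies in a member of the invariant open cover $\{\pi^{-1}(P_\gamma)\}$. We replace $j_0$ by an equivariant map $j$ that satisfies iii) and has distance less than $r$ from it. For example, take centres of mass of values of $j_0$ with respect to a fine invariant partition of unity that is smooth in the coordinates. Then iv) holds.
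\end{proof}

Let $\Phi=j\circ z[v]:X\to N$. Every proper $\Gamma$-CW complex maps to $\EG$, uniquely up to equivariant homotopy. Hence it suffices to show that
\begin{equation}\label{goal}
\Phi_*[X]=0\quad\text{in }KO_n^\Gamma(N).
\end{equation}

We recall how this class is described by a family index. The Thom class of $T_yN$ is the reduced class of the real half-spinor bundle on the sphere $T_yN\cup\{\infty\}$. We pull this bundle back by the usual smooth map $N\to T_yN\cup\{\infty\}$ that collapses the complement of $B_r(y)$. This gives an equivariant family $(E_y)_{y\in N}$ of bundles with metric connections over $N$. Outside $B_r(y)$, the bundle $E_y$ is identified with a trivial flat bundle $E_y^0$. The curvatures of the $E_y$ are uniformly bounded.

Kasparov's Poincar\'e duality \cite[Sect.~4]{Ka} states that the product with the Thom class $([E_y]-[E_y^0])_{y\in N}$ of the diagonal is an isomorphism
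\[ KO_n^\Gamma(N)\to KO_\Gamma^{-n}(N) \]
of modules over $KO_\Gamma(N)$. It maps $\Phi_*[X]$ to the relative index $\kappa$ of the families of $C\ell_n$-linear Dirac operators on $X$ twisted by $\Phi^*E_y$ and by $\Phi^*E_y^0$.

By Lemma \ref{lich}, the squares of the operators in the first family are uniformly positive outside compact sets. Such families are Fredholm, their index is homotopy invariant, and the relative index is the difference of the two indices, see \cite{GL83,Bu}. The second family is invertible. Thus
\begin{equation}\label{kappa}
\kappa=\ind\big(D_{\Phi^*E_y}\big)_{y\in N}\in KO_\Gamma^{-n}(N).
\end{equation}

\begin{lem}\label{detect}
Assume that $y^*\kappa=0$ in $KO^{-n}_\Gamma(\ti B)=KO^{-n}(B)$ for every principal $\Gamma$-bundle $\ti B\to B$ over a closed manifold and every equivariant map $y:\ti B\to N$. Then $\kappa=0$.
\end{lem}

\begin{proof}
Both $\Gamma$ and $K$ act freely on $\ti Y$. So $KO_\Gamma^{-n}(N)=KO_K^{-n}(Y)$, where $Y=\ti Y/\Gamma$. This is a finitely generated abelian group, since the closed $K$-manifold $Y$ has finite isotropy groups.

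Let $I\subset RO(K)$ be the augmentation ideal. Let $E_lK$ be highly connected closed free $K$-manifolds that exhaust $EK$, e.g.\ Stiefel manifolds. By the completion theorem of Atiyah and Segal \cite{AS}, the kernels of the maps
\[ KO_K^{-n}(Y)\to KO^{-n}\big((E_lK\times Y)/K\big) \]
define the $I$-adic topology. The assumption, applied to $\ti B=(E_lK\times\ti Y)/K$, says that $\kappa$ lies in all these kernels. Therefore $\kappa\in\bigcap_l I^l\,KO_K^{-n}(Y)$. By Krull's intersection theorem there is an element $a\in I$ with $\kappa=a\kappa$.

We view $a$ as a class of virtual rank zero in $KO_\Gamma(N)$. Then $\kappa=a^l\kappa$ is dual to $\Phi_*\big((\Phi^*a)^l\cap[X]\big)$ for every $l$. But $\Gamma$ acts freely on $X$, so $\Phi^*a$ is a class of virtual rank zero in $KO_\Gamma(X)=KO(M)$. Such a class is nilpotent, and hence $\kappa=0$.
\end{proof}

Now we come to the deformation of the family.

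\begin{lem}\label{zero}
For all $\ti B\to B$ and $y:\ti B\to N$ as in Lemma \ref{detect}, we have $y^*\kappa=0$.
\end{lem}

\begin{proof}
For $\gamma\in\Gamma$ and $b\in\ti B$ let $d_\gamma(b)$ be the distance from $y(b)$ to $j(P_\gamma)$. If $d_\gamma(b)<2r$, then $P_\gamma$ meets $j^{-1}(B_{2r}(y(b)))$. By Lemma \ref{target}.iv, this set lies in one $P_{\gamma_0}$, and so $\mathrm{dist}(\gamma o,\gamma_0o)\leq4R$. Consequently,
\begin{equation}\label{count}
\#\{\gamma\ |\ d_\gamma(b)<2r\}\leq T/16 .
\end{equation}
Put $r_k=(1+2^{-k})r$. Let $\omega_\gamma^k(b)\in[0,1]$ be a continuous function of $d_\gamma(b)$, the same for all $\gamma$, that is $1$ for $d_\gamma(b)\leq r_{k+1}$ and $0$ for $d_\gamma(b)\geq r_k$.\\

\emph{Ordering the steps.} Choose a finite open cover $\{B_i\}$ of $B$ with sections $s_i:B_i\to\ti B$ and a subordinate partition of unity $\chi_i$. We also regard $\chi_i$ as a function on $\ti B$. For $b\in\ti B$ over $B_i$, let $\tau_i(b)\in\Gamma$ be the element that moves the value of $s_i$ to $b$. Then $\tau_i$ is locally constant and $\tau_i(\gamma b)=\gamma\tau_i(b)$.

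By compactness, there are distinct elements $\gamma_1,\dots,\gamma_q$ with the following property. If $\chi_i(b)>0$ and $d_\gamma(b)<2r$, then $\gamma=\tau_i(b)\gamma_l$ for some $l$.\\

\emph{The stages.} We construct inductively metrics $g_b^k\in\G$ and functions $v_{\gamma,b}^k\in C_b^\infty(X)$. They will be continuous in $b$ and equivariant, and they will satisfy
\begin{equation}\label{indu}
|v^k_{\gamma,b}-v_\gamma|\leq\sum_{k'<k}\delta_{k'},\qquad\quad |\d v^k_{\gamma,b}|_{g_b^k}\leq L_k\quad\text{if }d_\gamma(b)\leq r_k .
\end{equation}
We start with $g_b^0=g_0$ and $v^0_{\gamma,b}=v_\gamma$.

Given stage $k$, we run through the pairs $(i,l)$ in lexicographic order. If $\chi_i(b)>0$, we put $\gamma=\tau_i(b)\gamma_l$ and perform the step of Definition \ref{step}, with $\delta=\delta_k$ and at scale $L_k$, that has
\[ \text{data }\ v^k_{\gamma,b}\qquad\text{and weight }\ t_{i,l}=16\,\chi_i(b)\,\omega^k_\gamma(b). \]
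Call its output $u_{i,l}$. Let $g_b^{k+1}$ be the metric at the end. The weights of the steps that belong to a given $\gamma$ add up to $16\,\omega_\gamma^k(b)$. Summing over these steps, we set
\[ v^{k+1}_{\gamma,b}=\big(1-\omega^k_\gamma(b)\big)v^k_{\gamma,b}+\frac1{16}\sum t_{i,l}\,u_{i,l} .\]

Steps depend continuously on their input, and steps of weight zero have no effect. So the new objects are continuous in $b$. They are equivariant, because replacing $b$ by $\gamma b$ translates the data of each step by $\gamma$ and changes neither the weights nor the order.

By \eqref{count}, the total weight is at most $T$. By \eqref{indu}, all data of positive weight are $L_k$-Lipschitz for $g_b^k$. Hence Proposition \ref{half} applies. Part b) gives \eqref{indu} for $k+1$, and part a) together with \eqref{choice} gives $S(g_b^k)\geq 1$ for all $k$.

If we multiply all weights of one stage by $s\in[0,1]$, part a) still applies. This joins $g_b^k$ to $g_b^{k+1}$ through continuous equivariant families of metrics with $S\geq1$.\\

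\emph{The homotopy of operators.} By \eqref{choice} and \eqref{indu}, the maps
\[ \Phi_b^k=j\circ z[(v^k_{\gamma,b})_\gamma]:X\to N \]
are well defined. Linear interpolation between $v_\gamma$ and $v^k_{\gamma,b}$ gives an equivariant homotopy from $\Phi$ to $\Phi_b^k$. For each $b$ it is constant outside a compact subset of $X$, locally uniformly in $b$.

Along the homotopies of metrics and maps, $S\geq1$ and the twisting curvature has compact support. By Lemma \ref{lich} the Dirac operators stay Fredholm. So by \eqref{kappa}, $y^*\kappa$ is the index of the family $D_b^k$ given by the metric $g_b^k$ and the bundle $(\Phi_b^k)^*E_{y(b)}$.

The curvature of this bundle vanishes at $x\in X$ unless $\Phi_b^k(x)\in B_r(y(b))$. Consider such a point and the coordinates $z_\gamma=\beta\circ v^k_{\gamma,b}$. If $z_\gamma(x)=0$, then $x$ is a minimum of $z_\gamma$ and $\d z_\gamma(x)=0$. If $z_\gamma(x)>0$, then $d_\gamma(b)<r$, and \eqref{indu} gives $|\d z_\gamma|_{g_b^k}\leq L_k\sup|\beta'|$. With Lemma \ref{target}.iii and cocompactness we obtain
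\[ |\d\Phi_b^k|_{g_b^k}(x)\leq CL_k, \]
where $C$ is independent of $k$, $b$ and $x$. Thus the twisting curvature is bounded by $C'L_k^2$ everywhere. For large $k$, Lemma \ref{lich} shows that $(D_b^k)^2\geq\frac18$ for all $b$. The index of this family is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Lemmas \ref{detect} and \ref{zero} give $\kappa=0$. By Poincar\'e duality this is \eqref{goal}.
\end{proof}

For the corollaries we use the theorem of Stolz and Jung, see \cite[Sect.~4]{RS01}. It states that a closed connected spin manifold of dimension $n\geq5$ has positive scalar curvature if and only if its class in the connective group $ko_n(B\Gamma)$ is represented by some spin manifold of positive scalar curvature over $B\Gamma$. In particular, this is the case if the class is zero.

\begin{proof}[Proof of Corollary \ref{GL}]
Taking the product with $J$ multiplies $\at$ by the Bott element, which is invertible in $KO$. So in both parts the necessity follows from Theorem \ref{main}. Now let $\at(M)=0$.

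i) The groups $KO_*(B\Gamma)$ arise from $ko_*(B\Gamma)$ by inverting the Bott element. Hence the $ko$-class of $M\times J^k$ vanishes for large $k$.

ii) The cofibre $\mathcal C$ of $ko\to KO$ has homotopy groups only in degrees $\leq-4$. In the Atiyah--Hirzebruch spectral sequence for $\mathcal C_{n+1}(B\Gamma)$, only homology of $\Gamma$ in degrees $\geq n+5$ occurs. So this group is zero, and $ko_n(B\Gamma)\to KO_n(B\Gamma)$ is injective. Hence the $ko$-class of $M$ vanishes.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Nov}]
If $\mu$ is injective, the conjecture is Corollary \ref{GL}.i. Conversely, assume the conjecture and let $\mu(x)=0$. By \cite{HH}, the product of $x$ with a power of the Bott element is represented by a closed spin manifold $M\to B\Gamma$ of dimension at least $5$. After surgery, $M$ is connected with fundamental group $\Gamma$. The conjecture gives $\sigma(M\times J^k)>0$ for some $k$, and Corollary \ref{GL}.i gives $x=0$.
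\end{proof}

\begin{ex}
Let $M_1$ be any closed aspherical spin manifold. Let $M_2$ be a closed simply connected spin manifold of dimension $n_2\geq5$ with $\alpha(M_2)\neq0$. Then
\[ \sigma(M_1\times M_2)=0 .\]
Indeed, $\at(M_1\times M_2)\in KO_*(M_1)$ is Poincar\'e dual to $\alpha(M_2)\cdot1\in KO^{-n_2}(M_1)$. This class is nonzero, as one sees by restricting to a point. So $\sigma\leq0$ by Theorem \ref{main}.

For the other inequality we follow Petean \cite{Pe}. The manifold $M_2$ is spin bordant to a disjoint union of manifolds that are Ricci-flat or have positive scalar curvature. By shrinking the second factor, their products with $M_1$ have $\sigma\geq0$. The manifold $M_1\times M_2$ is obtained from these products by surgeries of codimension at least $3$, which preserve $\sigma\geq0$ \cite{PY}.

If $M_2$ is one of Hitchin's exotic spheres, then $\at(M_1\times M_2)$ has order two and all higher $\widehat A$-genera vanish.
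\end{ex}

\begin{rem}
For groups with torsion, Stolz \cite{St02} outlines a proof that $\at(M)=0$ implies $\sigma(M\times J^k)>0$ for some $k$. Granting that result, Theorem \ref{main} extends Corollary \ref{GL}.i to all fundamental groups. We have not used it. Our arguments do not prove the injectivity of $\mu$, and they do not apply to manifolds without a spin structure.
\end{rem}

\appendix
\section{The deformation equation on manifolds of bounded geometry}\label{app}

We keep the notation of Section \ref{flat}. We use the Omori--Yau maximum principle: on a manifold of bounded geometry, every bounded smooth function has a maximizing sequence along which its gradient tends to zero and its Hessian is at most $o(1)$. All local elliptic estimates hold uniformly on balls of a fixed size.

\begin{lem}\label{exist}
For $(g,v,t)\in\G\times C_b^\infty(X)\times[0,16]$, equation \eqref{eq} has exactly one solution $u\in C_b^\infty(X)$ with $\sup|u-v|<\delta$. It depends continuously on $(g,v,t)$.
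\end{lem}

\begin{proof}
Let $Z=\sqrt\psi\,W^{-1}\nabla u=w\nu$ and $F=\lambda(u-v)\varphi$. Since $\psi$ is constant near $0$, both $Z$ and $\varphi$ are smooth functions of $\nabla u$ and $t$. The derivative $\mathcal M$ of $Z$ with respect to $\nabla u$ is symmetric, with the positive eigenvalues $w'(p)$ and $w/p$. So the equation is uniformly elliptic when $p$ is bounded.

The zeroth order coefficient of the linearization of $\Div_mZ-F$ is $-\lambda'\varphi\leq-\lambda_0\epsilon$. By the maximum principle and Schauder theory, the linearization is an isomorphism between the uniform H\"older spaces $C_b^{k+2,1/2}$ and $C_b^{k,1/2}$ for every $k\geq 0$. The maximum principle, applied to the difference of two solutions, also gives uniqueness. By the implicit function theorem, solvability is an open condition and the solution is continuous in the data.

For existence we replace $v$ by $sv$ with $s\in[0,1]$. At $s=0$ the solution is $u=0$. It remains to give a priori estimates, with constants $C$ that depend only on $g$, the fixed parameters and bounds for $v$ and its derivatives.

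Along an Omori--Yau sequence for $u-v$ we have $\d u-\d v\to0$ and $\nabla^2u\leq\nabla^2v+o(1)$. Thus $\epsilon\,\lambda(\sup(u-v))\leq C$. The infimum is treated in the same way. So $\lambda(u-v)$ is bounded, and $u-v$ stays a definite distance away from $\pm\delta$.

For the gradient we use Bochner's formula
\[ \Div_m(\nabla_ZZ)=\mathrm{tr}(\nabla Z\circ\nabla Z)+(\mathrm{Ric}+\nabla^2f)(Z,Z)+Z(F). \]
Here $\nabla Z=\mathcal M\circ\nabla^2u$ has real eigenvalues, so the first term on the right is nonnegative. Moreover, $\nabla_ZZ=w\,\mathcal M\nabla p$ where $p>0$. Assume that $\sup p>1+\sup|\d v|$, and take an Omori--Yau sequence for $p^2$. Along it the left-hand side is at most $o(1)$, and $Z(F)=w\varphi\lambda'(p-\nu v)+o(1)$. Therefore,
\[ \lambda_0\,(p-|\d v|)\leq C\,\frac w\varphi+o(1)\leq C\,p^\theta+o(1). \]
Since $\theta<1$, this bounds $\sup p$.

The interior H\"older estimate for the gradient \cite[Thm.~13.1]{GT} and the Schauder estimates now bound all derivatives of $u$. Hence the set of admissible $s$ is also closed.
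\end{proof}

\end{document}
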